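\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\GL}{\mathrm{GL}}
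\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{\textbf{S-duals of smooth affine spherical varieties are hyperspherical}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the S-dual of a hyperspherical cotangent bundle, defined by the Coulomb branch construction, is smooth and hyperspherical for the Langlands dual group, as predicted by relative Langlands duality. We also prove that Moore--Tachikawa varieties of every type are of finite type and have symplectic singularities.
\end{abstract}

\section{Introduction}

This paper has two aims. The first is to explain a feature of Cherkis bow varieties, and to extend it to all reductive groups. Nakajima and Takayama \cite{NT} realized the Coulomb branch of a quiver gauge theory of affine type $A$ as a symplectic reduction of a product of smooth pieces of two kinds, \emph{triangle} and \emph{two-way} parts. Interchanging the two kinds turns the Coulomb branch into the Higgs branch. This interchange is a special case of the S-duality of Gaiotto and Witten \cite{GW}, which assigns to a Hamiltonian space $M$ for a reductive group $G$ a Hamiltonian space $M^\vee$ for the Langlands dual group $G^\vee$. For $M=T^*X$ there is a mathematical definition of $M^\vee$ in the style of Coulomb branches \cite{BFN2,BZSV,Na}. Like a Coulomb branch, $M^\vee$ is often singular. Yet the dual of a two-way part is a triangle part, which is smooth.

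According to Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}, the reason should be that $X$ is spherical. Their relative Langlands duality is a conjectural pairing between \emph{hyperspherical} varieties for $G$ and for $G^\vee$. Their Plancherel algebra conjecture \cite[\S8.1]{BZSV} says that $M^\vee$ is the hyperspherical partner of $T^*X$.

Let $X$ be a smooth affine spherical $G$-variety such that the stabilizers in a Borel subgroup $B$ of points in the open $B$-orbit are connected. These are the conditions for $T^*X$ to be hyperspherical \cite[\S3.7]{BZSV}. We prove the following.
\begin{itemize}
\item $M^\vee$ is smooth and hyperspherical (Theorem~\ref{thm:main}). Hence it is the Whittaker induction of a symplectic representation $S$ of a reductive group $K$ along a homomorphism $K\times\SL_2\to G^\vee$.
\item The maximal torus of $K$ and the homomorphism from $\SL_2$ are the predicted ones: the torus comes from the weight lattice of $X$, and $\SL_2$ is principal in the dual of the Levi subgroup attached to $X$ (Theorem~\ref{thm:torus}).
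\item Over a $p$-adic field, the Plancherel density of the basic function of $X$ is a local $L$-factor (Corollary~\ref{cor:plancherel}).
\end{itemize}
The proofs do not use the classification of spherical varieties.

The second aim is to describe $M^\vee$ when $X$ is not spherical. Let $X=G\times^H\bN$, where $H$ is a connected reductive subgroup containing a regular semisimple element of $G$, and $\bN$ is a representation of $H$. We show that $M^\vee$ is a normal variety of finite type with symplectic singularities (Theorem~\ref{thm:sympl}). The diagonal subgroup $H\subset H^b$ gives the Moore--Tachikawa varieties \cite{MT}.

Our starting point is the same as in \cite{NT}: there is a flat morphism $\varpi\colon M^\vee\to\ft_H/W_H$ with a factorization property. In \cite{NT} this property is used to compare a Coulomb branch with a known model. We have no model, and study the singular locus directly. By factorization and induction it lies in $\varpi^{-1}(0)$. A Poisson subvariety of this fiber must contain a $G^\vee$-fixed point. An estimate for orders of vanishing at such a point shows that the grading of $\CC[M^\vee]$ is positive, and that the Poisson bracket is nondegenerate in degree one. The geometry of $B$-orbits on $X$ then produces functions of degree one whose Hamiltonian flows move the singular locus out of $\varpi^{-1}(0)$. So the singular locus is empty.

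\begin{Remark}
To our knowledge, the Plancherel algebra conjecture has so far been treated family by family. Besides the derived Satake equivalence, see for example \cite{BFGT,BFT,CMNO,De}. Its numerical form is known for large classes by \cite{Sa2,SW,WZ} and \cite[\S9]{BZSV}. The abelianization and filtration used below are those of Braverman, Finkelberg and Nakajima \cite{BFN1}, combined with a theorem of Ginzburg and Riche \cite{GR}. Symplectic singularities were established for Coulomb branches by Weekes \cite{We} (for many quivers) and Bellamy \cite{Bel} (in general), and for the affine closure of $T^*(G/U)$ by Gannon \cite{Ga}. The function $\Delta$ below is the exponent in the monopole formula, and also occurs in the temperedness criterion of \cite{BK}.
\end{Remark}

\begin{Remark}
We do not prove the whole conjecture. In \cite[\S4]{BZSV} there is a combinatorial recipe for $K$ and $S$, and we do not compare the component group and roots of our $K$, or the weights of our $S$, with it. We do not treat twisted cotangent bundles, nor the equivalence of categories in \cite[\S7]{BZSV}.
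\end{Remark}

In \S\ref{sec:def} we define $M^\vee$ and recall its abelianization. In \S\ref{sec:basic} we prove finite generation, normality and factorization, and show that the singularities are symplectic. In \S\ref{sec:fixed} we study $G^\vee$-fixed points, and in \S\ref{sec:borel} Borel orbits. The main theorem is proved in \S\ref{sec:main}, and \S\ref{sec:appl} contains applications.

\section{S-dual varieties}\label{sec:def}

\subsection{Definition}

By a \emph{triple} $(G,H,\bN)$ we mean connected complex reductive groups $H\subset G$ and a finite dimensional representation $\bN$ of $H$, such that the centralizer $T$ in $G$ of a maximal torus $T_H\subset H$ is a torus. Let $W_H$ be the Weyl group of $H$, and put $\fc=\ft_H/W_H$. Let $Y$ be the coweight lattice of $T_H$ and $Y^+$ the set of coweights dominant for $H$. We regard $Y$ as a sublattice of the weight lattice of $T^\vee$, and write $V_\nu$ for the irreducible representation of $G^\vee$ with extremal weight $\nu$.

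Let $\cO=\CC[[z]]$, and let $\iota\colon\Gr_H\to\Gr_G$ be the inclusion of affine Grassmannians. Let $\IC(V)$ be the perverse sheaf on $\Gr_G$ corresponding to a representation $V$ of $G^\vee$. We use two ring objects from \cite{BFN2}. One is the regular sheaf $\cA_R=\bigoplus_V V^*\otimes\IC(V)$, summed over irreducible $V$. The other is the complex $\cA_{H,\bN}$ on $\Gr_H$ whose equivariant cohomology is the coordinate ring of the Coulomb branch of $(H,\bN)$. Then $\cA=\cA_{H,\bN}\otimes^!\iota^!\cA_R$ is a ring object on $\Gr_H$.

\begin{Definition}
Put $A=H^*_{H_\cO}(\Gr_H,\cA)$. The \emph{S-dual} of $T^*X$, where $X=G\times^H\bN$, is $M^\vee=\Spec A$.
\end{Definition}

Up to the Chevalley involution of $G^\vee$, which does not affect our statements, $A$ is the Plancherel algebra of \cite[\S8]{BZSV}; see also \cite{Na}. It is a commutative algebra over $H^*_H(\mathrm{pt})=\CC[\fc]$, with a $G^\vee$-action. Let $\varpi\colon M^\vee\to\fc$ be the resulting morphism. We grade $A=\bigoplus A^d$ by the cohomological degree, corrected as in \cite[\S6.9.3]{NT} by adding $\langle\det\bN,\gamma\rangle$ on the component $\gamma\in\pi_1(H)$. Loop rotation gives a quantization, hence a Poisson bracket of degree $-2$.

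If a coweight $\nu$ acts on a vector space $E$, let $|E|_\nu$ be the sum of the absolute values of its weights. Put
\begin{equation}\label{eq:Delta}
\Delta(\nu)=\tfrac12|\fg|_\nu+|\bN|_\nu-|\fh|_\nu .
\end{equation}

\subsection{Abelianization}

Let $i_\nu$ be the inclusion of the point $z^\nu$. The sum $A^\ab$ of the spaces $A^\ab_\nu=H^*_{T_H}(i_\nu^!\cA)$, $\nu\in Y$, is an algebra. It is computed by two known results.

(a) \cite[\S4]{BFN1}. The algebra $\bigoplus_\nu H^*_{T_H}(i_\nu^!\cA_{H,\bN})$ is finitely generated. Restriction to the zero section identifies it with the Poisson subalgebra $\bigoplus_\nu\CC[\ft_H]e_\nu u^\nu$ of $\CC[T^*T_H^\vee]$. Here $u^\nu$ is the character $\nu$ of $T_H^\vee$, and $e_\nu=\prod_\chi\chi^{\max(0,-\langle\chi,\nu\rangle)}$, with $\chi$ running over the weights of $\bN$. The corrected degree of $e_\nu u^\nu$ is $|\bN|_\nu$.

(b) \cite[\S2, Lem.~3.6.2]{GR}. Choose a Borel subgroup $B\supset T$. The $\CC[\ft]$-modules $H^*_T(i_\nu^!\cA_R)$ are free. Their sum over all coweights of $T$ is isomorphic to the algebra $D=\bigoplus D_\nu=\CC[T^*(G^\vee/U^\vee)]$, which is finitely generated. With loop rotation one gets the algebra of asymptotic differential operators on $G^\vee/U^\vee$. The canonical map from costalks to hyperbolic restrictions corresponds to pulling back functions along $G^\vee\times\ft\to T^*(G^\vee/U^\vee)$. This morphism is an isomorphism over the regular elements of $\ft$.

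By the K\"unneth formula,
\begin{equation}\label{eq:ab}
A^\ab_\nu=e_\nu\,\CC[\ft_H]\otimes_{\CC[\ft]}D_\nu .
\end{equation}
No root of $G$ vanishes on $\ft_H$. Therefore
\begin{equation}\label{eq:gen}
A^\gen:=A^\ab\otimes_{\CC[\ft_H]}\CC(\ft_H)\cong\CC[G^\vee/T']\otimes\CC(\ft_H),
\end{equation}
where $T'$ is the kernel of $T^\vee\to T_H^\vee$. It is a torus, as $Y$ is a saturated sublattice. The isomorphism depends on $B$, which we are free to choose. The Poisson structure of $A^\gen$ is the reduction of that of $T^*T_H^\vee\times T^*(G^\vee/U^\vee)$. It is thus given by the symplectic form
\begin{equation}\label{eq:theta}
\omega=d\theta,\qquad \theta=\langle a,g^{-1}dg\rangle\qquad(g\in G^\vee,\ a\in\ft_H\subset\ft\subset\fg^{\vee*}).
\end{equation}

The localization theorem gives $A\otimes_{\CC[\fc]}\CC(\ft_H)\cong A^\gen$. As in \cite[\S5]{BFN1}, this is an isomorphism of Poisson algebras. The group $W_H$ acts on $A^\gen$, fixing $A$ and permuting the components $A^\gen_\nu$. We write $f=\sum f_\nu$ for the decomposition of $f\in A^\gen$. With a suitable overall sign, \eqref{eq:theta} gives
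\begin{equation}\label{eq:bracket}
\{p,f\}_\nu=(\partial_\nu p)f_\nu\qquad(p\in\CC[\ft_H]).
\end{equation}
The Weyl group invariants in $D_0$ form the ring $\CC[\fg^{\vee*}]$. Hence the moment map $\mu=\Ad^*_g a$ is a morphism $M^\vee\to\fg^{\vee*}$, of degree $2$. It takes nilpotent values on $\varpi^{-1}(0)$.

\subsection{Monopole formula}

For $\nu\in Y^+$ let $A_{\le\nu}$ be the cohomology with support in the closure of the orbit $\Gr_H^\nu$, and let $\gr_\nu A=A_{\le\nu}/A_{<\nu}$. Let $W_\nu\subset W_H$ be the stabilizer of $\nu$, and let $\epsilon_\nu$ be the $T_H$-equivariant Euler class of $T_{z^\nu}\Gr_H^\nu$. It is a product of roots of $H$, and $\epsilon_{\nu+\nu'}=\epsilon_\nu\epsilon_{\nu'}$.

\begin{Proposition}\label{prop:filt}
\textup{(1)} $\gr_\nu A\cong(A^\ab_\nu)^{W_\nu}$, and this subspace generates $A^\ab_\nu$ over $\CC[\ft_H]$. The algebra $A$ is free over $\CC[\fc]$, so $A\subset A^\gen$. Moreover $A^{G^\vee}=\CC[\fc]$.

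\textup{(2)} Let $f\in A_{\le\nu}$ have class $[f]\in\gr_\nu A$. Then $f_\nu=[f]/\epsilon_\nu$, and $f_{\nu'}=0$ unless the dominant conjugate of $\nu'$ is $\le\nu$. In particular $\gr A$ is a subalgebra of $A^\ab$.

\textup{(3)} $\gr_\nu A$ lives in degrees $\Delta(\nu)+2\mathbb Z_{\ge0}$, and its lowest piece is $V_\nu^*$.
\end{Proposition}

\begin{proof}
The cohomology with support in $\Gr_H^\nu$ is $H^*_{Z_H(\nu)}(i_\nu^!\cA)$, with degrees lowered by $2\dim\Gr_H^\nu=|\fh|_\nu$. For irreducible $V$, all costalks of $\IC(V)$ lie in degrees of one parity, and the costalks of $\cA_{H,\bN}$ are even before the correction. So the long exact sequences of the filtration split into short ones, which gives (1). Part (2) is the localization formula at the smooth point $z^\nu$ of the orbit closure. For (3), the costalk of $\IC(V)$ at $z^\nu$ lies in degrees $\ge\frac12|\fg|_\nu$. Equality occurs only for $V=V_\nu$, and the costalk is then one dimensional.
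\end{proof}

Let $c_{V,\nu}(t)$ be the Poincar\'e polynomial of $i_\nu^!\IC(V)$, and $P_\nu(t)$ the Poincar\'e series of $\CC[\ft_H]^{W_\nu}$. The graded dimension of $(V\otimes A)^{G^\vee}$ is then the finite sum
\begin{equation}\label{eq:monopole}
\chi_V(t)=\sum_{\nu\in Y^+}t^{|\bN|_\nu-|\fh|_\nu}\,c_{V,\nu}(t)\,P_\nu(t).
\end{equation}

\section{Basic properties}\label{sec:basic}

\subsection{Finite generation}

\begin{Proposition}
$A$ is a finitely generated domain.
\end{Proposition}

\begin{proof}
It is a domain because $A^\gen$ is. By \eqref{eq:ab}, $A^\ab$ is a quotient of the ring of invariants of a torus acting on the tensor product of the algebras in (a) and (b). So it is finitely generated. The same holds for $A^\ab_+=\bigoplus_{\nu\in Y^+}A^\ab_\nu$, as the monoid $Y^+$ is finitely generated. By Proposition~\ref{prop:filt}(1), $A^\ab_+$ is generated as a module over $\gr A$ by $\CC[\ft_H]$, which is finite over $\CC[\fc]\subset\gr A$. By the Artin--Tate lemma $\gr A$ is finitely generated. Lifts of its generators generate $A$, by induction on the dominance order.
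\end{proof}

\subsection{Normality}

\begin{Lemma}\label{lem:abnormal}
Let $x\in A^\gen_\nu$ and $0\ne y\in A^\ab_{\nu'}$. If $yx^n\in A^\ab$ for all $n\ge0$, then $x\in A^\ab_\nu$.
\end{Lemma}

\begin{proof}
Choose $B$ so that $\nu$ is dominant for $G$. The variety $\mathcal Y=T^*(G^\vee/U^\vee)\times_\ft\ft_H$ is smooth and irreducible. By \eqref{eq:ab} we have $A^\ab_\lambda\subset e_\lambda\CC[\mathcal Y]_\lambda$ for all $\lambda$. Equality holds for $\lambda=\nu$, since dominant line bundles on the cotangent bundle of the flag variety have no higher cohomology \cite{Br}. Now $e_\nu^n$ divides $e_{-\nu'}e_{\nu'+n\nu}$. Hence $e_{-\nu'}\,y\,(x/e_\nu)^n$ is regular on $\mathcal Y$ for all $n$. It follows that $x/e_\nu$ has no poles on $\mathcal Y$.
\end{proof}

\begin{Proposition}
$A$ is normal.
\end{Proposition}

\begin{proof}
The ring $A\otimes_{\CC[\fc]}\CC(\fc)=(A^\gen)^{W_H}$ is normal. So an element $f$ of the normalization has the form $f'/p$, with $f'\in A$ and $p\in\CC[\fc]$. There is also $0\ne c\in A$ with $cf^n\in A$ for all $n$.

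Choose a translation invariant total order on $Y$ in which the positive coroots of $H$ are positive. The leading term of an element of $A^\gen$ is its nonzero component with the largest index. Leading terms are multiplicative. By Proposition~\ref{prop:filt}(2), the leading term of an element of $A$ lies in $\epsilon_\lambda^{-1}\gr_\lambda A$ for some $\lambda\in Y^+$.

Let $f_\nu$ be the leading term of $f$. Lemma~\ref{lem:abnormal}, applied to the leading terms of the $cf^n$, shows that $\epsilon_\nu f_\nu\in A^\ab_\nu$. This element equals $[f']/p$, so it is $W_\nu$-invariant and lies in $\gr_\nu A$. Subtracting a lift in $A_{\le\nu}$ from $f$ lowers the leading index. Only finitely many dominant indices can occur in this process, so $f\in A$.
\end{proof}

\subsection{Factorization property}

Let $0\ne a_0\in\ft_H$. Let $Z\subset T_H$ be the smallest subtorus whose Lie algebra $\fz$ contains $a_0$. Put $G_0=Z_G(Z)$, $H_0=Z_H(Z)$ and
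\begin{equation}\label{eq:reduced}
(G',H',\bN')=(G_0/Z,\ H_0/Z,\ \bN^Z).
\end{equation}
This is a triple with $\rk H'<\rk H$, and $G'^\vee\subset G_0^\vee\subset G^\vee$. We denote its S-dual and related objects with primes.

\begin{Proposition}\label{prop:fact}
Over an \'etale neighborhood of the image of $a_0$ in $\fc$, the variety $M^\vee$ is isomorphic to an open subset of $(G^\vee\times^{G'^\vee}M'^\vee)\times\fz$. The pull-back of $\omega$ to $G^\vee\times M'^\vee\times\fz$ is the sum of $\omega'$ and a regular $2$-form.
\end{Proposition}

\begin{proof}
Choose a parabolic subgroup $P\subset G$ with Levi factor $G_0$, and take $B\subset P$. The map $\ft_H/W_{H_0}\to\fc$ is \'etale at $a_0$, and the base change of $A$ along it is $H^*_{H_0}(\Gr_H,\cA)$. Consider the following three $H_0$-equivariant maps.
\begin{enumerate}
\item The push-forward from $\Gr_{H_0}$ to $\Gr_H$.
\item The restriction $\cA_{H_0,\bN}\to\cA_{H_0,\bN^Z}$.
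\item The map from the $!$-restriction of $\IC(V)$ to $\Gr_{G_0}$, to its hyperbolic restriction along $\Gr_P$. The latter is $\IC(V|_{G_0^\vee})$ up to shifts.
\end{enumerate}
Each induces an isomorphism on equivariant cohomology after localizing at $a_0$. For the first and third this is the localization theorem, since $\Gr_{H_0}$ and $\Gr_{G_0}$ are the fixed loci of $a_0$ in $\Gr_H$ and $\Gr_P$. On costalks the second multiplies by weights of $\bN/\bN^Z$, and these do not vanish at $a_0$.

We obtain an isomorphism, near $a_0$, between the base change of $A$ and $(\CC[G^\vee]\otimes A_0)^{G_0^\vee}$, where $A_0$ is the algebra of $(G_0,H_0,\bN^Z)$. The three maps are intermediate steps in the construction of the embedding of $A$ into the right hand side of \eqref{eq:gen}. So the isomorphism commutes with these embeddings, and is therefore multiplicative.

Next, $Z$ is central in $G_0$ and acts trivially on $\bN^Z$. The maps $\Gr_{G_0}\to\Gr_{G'}$ and $\Gr_{H_0}\to\Gr_{H'}$ are isomorphisms on each reduced connected component, and $\Gr_{H_0}$ is the preimage of $\Gr_{H'}$. After choosing a splitting $\fg_0=\fg'\oplus\fz$, we get
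\[
(V\otimes A_0)^{G_0^\vee}=(V\otimes A')^{G'^\vee}\otimes\CC[\fz]
\]
for each representation $V$ of $G_0^\vee$. This is again compatible with \eqref{eq:gen}, and the first assertion follows.

In the coordinates \eqref{eq:gen} the morphism to $M^\vee$ is $(g,(g',a'),\zeta)\mapsto(gg',a'+\zeta)$. Hence $\theta$ pulls back to $\theta'+\langle\mu'+\zeta,g^{-1}dg\rangle$, which gives the second assertion.
\end{proof}

\subsection{Symplectic singularities}

A normal variety has \emph{symplectic singularities} if its smooth locus has a symplectic form that extends regularly to a resolution \cite{Bea}.

\begin{Theorem}\label{thm:sympl}
For every triple, $M^\vee$ is a normal affine variety with symplectic singularities, of dimension $\dim G-\rk G+2\rk H$.
\end{Theorem}

\begin{proof}
The dimension is read off from \eqref{eq:gen}. Let $\omega$ be the rational $2$-form on $M^\vee$ inverse to the Poisson structure. It suffices to show that $\omega$ is regular on a resolution $\widetilde M$. Indeed, on the smooth locus of $M^\vee$ both $\omega$ and its inverse are then regular.

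We use induction on $\rk H$. If $H$ is trivial, $M^\vee$ is a point. In general, Proposition~\ref{prop:fact} and the induction hypothesis show that any polar divisor of $\omega$ on $\widetilde M$ lies over $0\in\fc$.

Take a prime divisor over $0$. Let $R$ be the local ring of a divisor above it in the normalization of $\widetilde M$ in $\mathbb K=\CC(G^\vee/T'\times\ft_H)$. Regularity of a form can be tested on a finite cover, so it is enough to show that $\theta$ is regular at $R$. The coordinate $a$ is regular at $R$ and vanishes on the divisor. The moment map $\mu=\Ad_g^*a$ is also regular at $R$.

Since $T'$ is a torus, the tautological $\mathbb K$-point of $G^\vee/T'$ lifts to $g\in G^\vee(\mathbb K)$. Write $g=kb$ with $k\in G^\vee(R)$ and $b\in B^\vee(\mathbb K)$. Let $\tau\in T^\vee(\mathbb K)$ be the image of $b$. Then
\[
\theta=\langle\mu,dk\,k^{-1}\rangle+\langle a,\tau^{-1}d\tau\rangle .
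\]
The first term is regular. So is the second, because $\tau^{-1}d\tau$ has at most a logarithmic pole and $a$ vanishes on the divisor.
\end{proof}

\section{Fixed points}\label{sec:fixed}

The triple is arbitrary in this section.

\subsection{Poisson subvarieties of the central fiber}

\begin{Lemma}\label{lem:fixed}
A nonempty closed Poisson subvariety $\Sigma\subset\varpi^{-1}(0)$ of $M^\vee$ contains a $G^\vee$-fixed point.
\end{Lemma}

\begin{proof}
We may assume that $\Sigma$ is irreducible. It is $G^\vee$-stable since the action is Hamiltonian. So $\mu(\Sigma)$ is dense in the closure of a nilpotent orbit $\mathbb O$. Take a smooth point $x\in\Sigma$ with $e=\mu(x)\in\mathbb O$. Then $d\mu(T_x\Sigma)\subset T_e\mathbb O$. Thus, for $\xi$ in the stabilizer $\fg^\vee_e$, the function $\langle\mu,\xi\rangle|_\Sigma$ is critical at $x$, and the vector field of $\xi$ vanishes at $x$. Hence $G^\vee x\to\mathbb O$ is a finite cover.

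The boundary of $\mathbb O$ has codimension at least two. Therefore $\Spec\CC[G^\vee x]$ is finite and surjective over $\overline{\mathbb O}$. Its points over $0$ are fixed by $G^\vee$, and it maps equivariantly to the affine variety $\Sigma$.
\end{proof}

\subsection{Order of vanishing}

\begin{Proposition}\label{prop:positive}
Suppose that $\varpi^{-1}(0)$ contains a $G^\vee$-fixed point. Then $\Delta(\nu)>0$ for all $0\ne\nu\in Y$. Moreover $A^0=\CC$, and the bracket $A^1\times A^1\to\CC$ is nondegenerate.
\end{Proposition}

\begin{proof}
The fixed point is the unique closed orbit in $\varpi^{-1}(0)$, so its ideal $\fm$ is homogeneous. Put $\fn=\{f\in\fm\mid\{f,\fm\}\subset\fm\}$. This is a homogeneous $G^\vee$-stable ideal containing $\fm^2$ and the components of $\mu$. The Jacobi identity gives $\{\fn,\fn\}\subset\fn$. Define
\[
F^j=\sum_{r+2s\ge j}\fm^r\fn^s .
\]
By the Leibniz rule, $\{F^i,F^j\}\subset F^{i+j-2}$.

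\begin{Claim}
If $0\ne p\in F^j$ is a homogeneous $G^\vee$-invariant, then $j\le\deg p$.
\end{Claim}

The Rees algebra $\bigoplus_{j\ge0}F^j$ is finitely generated. Hence so is its ring of invariants, and each module of covariants is finitely generated over that ring. An invariant of degree $0$ is a constant, so does not lie in $F^1$ unless it is zero. Therefore the ratio $j/\deg p$, for nonconstant homogeneous invariants $p\in F^j$, attains a maximum $\kappa$ on one of finitely many generators. For the same reason, for each irreducible $V$ there is a constant $C_V$ such that
\begin{equation}\label{eq:cov}
j\le\kappa\deg f+C_V
\end{equation}
for all nonzero homogeneous $f\in F^j$ in the $V$-isotypic component.

Let $p\in F^j$ attain the maximum. Choose $\nu\in Y^+$ with $\partial_\nu p\ne0$, and a homogeneous isotypic $f\in A$ with $f_\nu\ne0$. By \eqref{eq:bracket}, the elements $\{p,\cdot\}^kf$ are all nonzero. They lie in the same isotypic component, belong to $F^{k(j-2)}$, and have degree $\deg f+k(\deg p-2)$. Letting $k\to\infty$ in \eqref{eq:cov} gives $j-2\le\kappa(\deg p-2)=j-2\kappa$. Thus $\kappa\le1$, and the claim follows.

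Now fix $0\ne\nu\in Y^+$, and put $d=\Delta(\nu)$, $V=V_\nu$. Since $\Delta(-\nu)=d$, Proposition~\ref{prop:filt} gives
\[
\phi\in(V\otimes A^d)^{G^\vee},\qquad\psi\in(V^*\otimes A^d)^{G^\vee}
\]
with $\phi_\nu\ne0$ and $\psi_{-\nu}\ne0$. Here we used that $W_H$ permutes the components. At $g=1$ these two components take values in mutually dual extremal weight lines, so $\langle\psi_{-\nu},\phi_\nu\rangle\ne0$.

Let $c=(\mu,\mu)$, for an invariant form that is positive definite on real coweights. It lies in $F^4$ and has degree $4$. By \eqref{eq:bracket},
\[
q_k:=\langle\psi,\{c,\cdot\}^k\phi\rangle=\sum_{\lambda\in Y}\langle\psi_{-\lambda},\phi_\lambda\rangle\,(\partial_\lambda c)^k .
\]
The linear functions $\partial_\lambda c$ on $\ft_H$ are pairwise distinct. By the Vandermonde determinant, some $q_k$ is nonzero. It is an invariant of degree $2d+2k$. If the components of $\phi$ and $\psi$ lie in $F^r$ and $F^s$, then $q_k\in F^{r+s+2k}$. So the claim gives
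\begin{equation}\label{eq:rs}
r+s\le2d .
\end{equation}
As $V$ is nontrivial, we can take $r=s=1$. Hence $d\ge1$. By Proposition~\ref{prop:filt}(3), $A$ is then nonnegatively graded and $A^0=\CC$.

Suppose that the bracket on $A^1$ has a nonzero radical. The radical is contained in $\fn$, for degree reasons. It contains the components of some nonzero $\phi\in(V\otimes A^1)^{G^\vee}$ with $V$ irreducible. If $\phi_\nu$ is the leading term, then $\Delta(\nu)=1$ and $V=V_\nu$. For this $\phi$ we can take $r=2$, $s=1$, $d=1$, contradicting \eqref{eq:rs}.
\end{proof}

\section{Borel orbits}\label{sec:borel}

Put $\cF=G/B\times\bN$. The $H$-orbits on $\cF$ correspond to the $B$-orbits on $X=G\times^H\bN$, with the same stabilizers.

\begin{Definition}
We call $(G,H,\bN)$ \emph{spherical} if $H$ has finitely many orbits on $\cF$ and all stabilizers are connected.
\end{Definition}

The results of \S\ref{subsec:conn} are standard, but we include the short proofs.

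\subsection{Connectedness of stabilizers}\label{subsec:conn}

\begin{Lemma}\label{lem:inherit}
Suppose that $H$ has finitely many orbits on $\cF$, with connected stabilizers. Let $Z\subset T_H$ be a subtorus. Then each component of $\cF^Z$ is isomorphic, as a $Z_H(Z)$-variety, to the product of $\bN^Z$ and the flag variety of $Z_G(Z)$. The group $Z_H(Z)$ has finitely many orbits on it, with connected stabilizers.
\end{Lemma}

\begin{proof}
The description of the components is well known. For an $H$-orbit $O$, a comparison of tangent spaces shows that every $Z_H(Z)$-orbit in $O^Z$ is open. Finally, the centralizer of a torus in a connected group is connected.
\end{proof}

Taking $Z=T_H$, we see that $Z_G(T_H)$ is automatically a torus. The lemma also shows that the triple \eqref{eq:reduced} is spherical if $(G,H,\bN)$ is.

\begin{Lemma}\label{lem:conn}
Let $X$ be a smooth affine spherical $G$-variety whose open $B$-orbit has connected stabilizers. Then $X\cong G\times^H\bN$ for a spherical triple.
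\end{Lemma}

\begin{proof}
We have $X\cong G\times^H\bN$ with $H$ reductive by Luna's slice theorem \cite{Lu}, and $B$ has finitely many orbits (see \cite{Kn}). The group $H$ is connected, since it acts transitively on the open orbit in $\cF$ with connected stabilizers. It remains to show that all $B$-stabilizers are connected.

The \emph{weight lattice} of a $B$-orbit is the group of characters of $B$ trivial on its stabilizers. The stabilizers are connected if and only if this lattice is saturated. Let $\Gamma$ be the monoid of highest weights of $\CC[X]$. It generates the weight lattice $\Lambda_X$ of the open orbit, and is saturated in $\Lambda_X$ since $X$ is normal. The ideal of a $G$-orbit closure is prime, so the highest weights of its coordinate ring form a face of $\Gamma$. A face generates a saturated sublattice of $\Lambda_X$. Thus the open $B$-orbit in each $G$-orbit has connected stabilizers.

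If a $B$-orbit $O$ is not open in $GO$, there is a minimal parabolic $P\supset B$ with $\dim PO>\dim O$. Write $PO=P/Q$, so that its $B$-orbits correspond to the $Q$-orbits on $P/B=\mathbb P^1$. By descending induction on dimension, the open $Q$-orbit has connected stabilizers. Hence $Q$ is connected. So $O$ corresponds to a fixed point, and its stabilizer is $Q$.
\end{proof}

We will use the local structure theorem \cite{BLV} in the following form. For a spherical variety, let $L$ be the standard Levi factor of the parabolic subgroup stabilizing the open $B$-orbit. Then the $B$-stabilizer of a suitable point of this orbit is $B\cap L_0$, where $[L,L]\subset L_0\subset L$.

\subsection{A coweight of degree one}

For $y\in\cF$ let $N_y=T_y\cF/\fh y$ be the normal space to the orbit. If $\nu$ is a coweight of the stabilizer $H_y$, then $|T_y\cF|_\nu=\frac12|\fg|_\nu+|\bN|_\nu$. Therefore
\begin{equation}\label{eq:normal}
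\Delta(\nu)=|N_y|_\nu-|\fh_y|_\nu .
\end{equation}

\begin{Proposition}\label{prop:one}
Let $(G,H,\bN)$ be spherical, with $H\ne1$ and $\Delta>0$ on $Y\setminus\{0\}$. Then there is $\nu\in Y$ with $\Delta(\nu)=1$, such that either $2\nu$ is not a coroot of $G$ or $-\nu\notin W_H\nu$.
\end{Proposition}

\begin{proof}
By \eqref{eq:normal}, the stabilizers of the open orbit contain no nontrivial torus. Some stabilizers do, as $T_H$ has fixed points. Choose an orbit $O$ of maximal dimension with this property; it is not open. Choose $y\in O$ and a maximal torus $Z$ of $H_y$, with $Z\subset T_H$.

No element $1\ne s\in Z$ fixes a nonzero vector in $N_y$. Otherwise $s$ would fix points near $y$ outside $O$. Such points lie in orbits of larger dimension. Their stabilizers are connected and contain the semisimple element $s$, hence contain a nontrivial torus. This contradicts the choice of $O$.

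It follows that $Z\cong\CC^\times$, and that a generator $\nu$ of its coweight lattice has weights $\pm1$ on $N_y$. As $N_y^\nu=0$, the point $y$ lies in the open $Z_H(\nu)$-orbit of its component of $\cF^\nu$. By Lemma~\ref{lem:inherit} and the local structure theorem, the centralizer $H_y^\nu$ of $\nu$ in $H_y$ is a Borel subgroup of a reductive group. Its maximal torus $Z$ is central in it, so $H_y^\nu=Z$. Hence $|\fh_y|_\nu\ge\dim H_y-1$. On the other hand, since $H$ has an open orbit,
\[
|N_y|_\nu=\dim N_y=\dim\cF-\dim H+\dim H_y\le\dim H_y .
\]
By \eqref{eq:normal} we get $\Delta(\nu)\le1$, so $\Delta(\nu)=1$.

Suppose now that $2\nu=\alpha^\vee$ is a coroot of $G$, and that some $n\in H$ conjugates $\nu$ to $-\nu$. Choose $B\supset T$ so that $\alpha$ is simple, and let $P$ be the corresponding minimal parabolic. Consider the $\mathbb P^1$-bundle $\cF\to\overline\cF=G/P\times\bN$. It maps the component $C=Z_G(\nu)B/B\times\bN^\nu$ of $\cF^\nu$ isomorphically onto a component $\overline C$ of $\overline\cF{}^\nu$.

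Let $y'$ be a point of the open $Z_H(\nu)$-orbit in $C$, and $\bar y$ its image. All components of $\cF^\nu$ are isomorphic, so $H_{\bar y}^\nu=H_{y'}^\nu=Z$. We have $n\in Z_G(\nu)\dot s_\alpha$ with $\dot s_\alpha\in P$. Hence $n$ preserves $\overline C$ and its open orbit. After multiplying $n$ by an element of $Z_H(\nu)$, we may assume that $n\in H_{\bar y}$.

The group $H_{\bar y}$ acts on the fiber $\mathbb P^1$ with an open orbit and connected stabilizers, so it is connected. Its maximal torus $Z$ is inverted by $n$. Thus it has a Levi subgroup that is semisimple of rank one and contains $Z$. As $\langle\alpha,\nu\rangle=1$, this subgroup maps isomorphically onto the automorphism group $\PGL_2$ of the fiber.

The normal space to the orbit $H\bar y$ is now a representation of $\PGL_2$. It has no zero weight, because $\bar y$ lies in the open orbit of $\overline C$. So it is zero, and $H\bar y$ is open. Since $H_{\bar y}$ is transitive on the fiber, $Hy'$ is open too. But $y'$ is fixed by $Z$, a contradiction.
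\end{proof}

\section{S-duals as hyperspherical varieties}\label{sec:main}

\subsection{Statement}

Let $M$ be a smooth affine Hamiltonian $G^\vee$-variety, with a commuting $\CC^\times$-action that scales the symplectic form with weight $2$. Let $\mathsf E$ be the vector field of this action. Following \cite[\S3.5]{BZSV}, $M$ is \emph{hyperspherical} if the following hold.
\begin{enumerate}
\item The $G^\vee$-invariant rational functions Poisson commute.
\item The image of the moment map meets the nilpotent cone.
\item The generic stabilizer is connected.
\item The $\CC^\times$-action is \emph{neutral}. To state this, let $x$ be a point of the closed $G^\vee\times\CC^\times$-orbit. Let $K=G^\vee_x$, and let
\[
S=(\fg^\vee x)^\perp/(\fg^\vee x\cap(\fg^\vee x)^\perp)
\]
be the symplectic normal space. One requires that $f=\mu(x)$ lie in an $\mathfrak{sl}_2$-triple centralized by $K$, with semisimple element $h$ and $[h,f]=2f$, such that $\mathsf E-h$ vanishes at $x$ and acts on $S$ as the identity.
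\end{enumerate}
Such an $M$ is the Whittaker induction of $S$ along $K\times\SL_2\to G^\vee$ \cite[Th.~3.6.1]{BZSV}.

\begin{Theorem}\label{thm:main}
Let $X$ be a smooth affine spherical $G$-variety whose open $B$-orbit has connected stabilizers. Then the S-dual $M^\vee$ of $T^*X$ is smooth and hyperspherical.
\end{Theorem}

By Lemma~\ref{lem:conn}, $X$ comes from a spherical triple.

\subsection{Smoothness}

We use induction on $\rk H$. If $H=1$, then $M^\vee$ is a point. Let $H\ne1$, and suppose that the singular locus $\Sigma$ is nonempty. It is preserved by all derivations, so it is a Poisson subvariety. By Proposition~\ref{prop:fact}, Lemma~\ref{lem:inherit} and the induction hypothesis,
\begin{equation}\label{eq:central}
\Sigma\subset\varpi^{-1}(0).
\end{equation}
By Lemma~\ref{lem:fixed}, $\Sigma$ contains a $G^\vee$-fixed point. So Proposition~\ref{prop:positive} applies. Thus $\Delta>0$ away from $0$, the bracket on $A^1$ is nondegenerate, and by Proposition~\ref{prop:filt}(3)
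\begin{equation}\label{eq:degone}
\mathbf V:=(A^1)^*\cong\bigoplus_{\nu\in Y^+,\ \Delta(\nu)=1}V_\nu .
\end{equation}

Let $\pi\colon M^\vee\to\mathbf V$ be the natural morphism. For $f\in A^1$ the derivation $\{f,\cdot\}$ has degree $-1$, so it is locally nilpotent and defines a flow. These flows preserve $\Sigma$. By nondegeneracy they cover all translations of $\mathbf V$. Hence $\pi(\Sigma)=\mathbf V$.

We claim that $\mathbf V$ has a nonconstant $G^\vee$-invariant function. Take $\nu$ as in Proposition~\ref{prop:one}.
\begin{itemize}
\item If $-\nu\notin W_H\nu$, then $V_\nu$ and $V_{-\nu}=V_\nu^*$ occur as distinct summands of \eqref{eq:degone}. The pairing between them is an invariant.
\item If $-\nu\in W_H\nu$, then $2\nu$ is not a root of $G^\vee$, and $\pm\nu$ are both weights of $V_\nu$. Let $v$ be the sum of unit vectors of weights $\nu$ and $-\nu$, for a Hermitian form invariant under a maximal compact subgroup. Then $v$ is orthogonal to $\fg^\vee v$. By the Kempf--Ness theorem its orbit is closed, so some invariant separates $v$ from $0$.
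\end{itemize}
Pulling back by $\pi$, we get a homogeneous element of positive degree in $A^{G^\vee}=\CC[\fc]$ that does not vanish identically on $\Sigma$. This contradicts \eqref{eq:central}. Therefore $M^\vee$ is smooth, and it is symplectic by Theorem~\ref{thm:sympl}.

By \eqref{eq:gen}, the generic fiber of $\varpi$ is a single orbit $G^\vee/T'$, and $T'$ is connected. This gives conditions 1 and 3. Condition 2 holds because $\varpi$ is surjective.

\subsection{$\CC^\times$-action}\label{subsec:neutral}

It remains to prove neutrality. We first show that it holds after a correction, and then that the correction is zero.

The invariants of degree $2$ are the $W_H$-invariant linear functions on $\ft_H$. By \eqref{eq:bracket} they are the moment maps of a torus $C$, which acts on $A$ through the grading by $\pi_1(H)$. We identify them with elements of $\operatorname{Lie}C$. Put $\hat G=G^\vee\times C$, with moment map $\hat\mu$. It has the same invariants as $G^\vee$.

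Let $x$ be a point of the closed $G^\vee$-orbit in $\varpi^{-1}(0)$. This orbit is stable under $C\times\CC^\times$. Let $\hat K\subset\hat G$ and $\tilde K\subset\hat G\times\CC^\times$ be the stabilizers of $x$. Both are reductive, and $\tilde K/\hat K=\CC^\times$. Put $E=T_xM^\vee/\hat\fg x$. Since $\hat G\times\CC^\times$ has no nonconstant invariants, Luna's theorem \cite{Lu} gives an equivariant isomorphism
\begin{equation}\label{eq:luna}
M^\vee\cong\hat G\times^{\hat K}E,\qquad\text{so that}\quad A^{G^\vee}=\CC[E]^{\hat K}.
\end{equation}
The element $f=\hat\mu(x)$ is nilpotent. The symplectic form gives an exact sequence
\begin{equation}\label{eq:slice}
0\to S\to E\to(\hat\fg_f/\hat{\mathfrak k})^*\to0 .
\end{equation}

The reductive group $\tilde K$ scales $f$. So we can complete $f$ to an $\mathfrak{sl}_2$-triple centralized by $\hat K$, with $h$ fixed by $\tilde K$. We can also choose a $\tilde K$-fixed $\eta\in\hat\fg$ such that $\mathsf E-\eta$ vanishes at $x$. Then $[\eta,f]=2f$, so $\eta-h$ centralizes $f$. The differential of $\langle\hat\mu,\eta-h\rangle$ at $x$ is therefore a $\hat K$-invariant linear function on $E$, of degree $2$. By \eqref{eq:luna} it is the differential of some $\zeta_1\in\operatorname{Lie}C$. Thus $\mathsf E-\zeta_1-h$ vanishes at $x$.

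This vector field scales $\omega$ with weight $2$. So it acts on $S$ as $1+\sigma$, with $\sigma\in\mathfrak{sp}(S)$ commuting with $\tilde K$. Extend the quadratic Hamiltonian of $\sigma$ to $E$ by an equivariant projection $E\to S$. It is $\hat K$-invariant of degree $2$, so by \eqref{eq:luna} it is an element $\zeta_2\in\operatorname{Lie}C$. The vector field of $\zeta_2$ vanishes at $x$ and acts on $S$ by $\sigma$. With $\zeta=\zeta_1+\zeta_2$, the field $\mathsf E-\zeta$ therefore satisfies the neutrality condition.

Let $V$ be an irreducible representation of $\hat G$. Let $\hat\chi_V$ and $\hat\chi^0_V$ be the graded dimensions of $(V\otimes A)^{\hat G}$ for $\mathsf E$ and for $\mathsf E-\zeta$. Then $\hat\chi_V=t^{m}\hat\chi^0_V$ and $\hat\chi_{V^*}=t^{-m}\hat\chi^0_{V^*}$, where $m$ is the scalar by which $\zeta$ acts on the relevant isotypic component of $A$.

We have $\hat\chi_V=\hat\chi_{V^*}$. Indeed, both are partial sums of \eqref{eq:monopole}, and they are matched by replacing $\nu$ with the dominant conjugate of $-\nu$.

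We also have $\hat\chi^0_V=\hat\chi^0_{V^*}$. By \eqref{eq:luna}, $\hat\chi^0_V$ is the graded dimension of $(V\otimes\Sym E^*)^{\hat K}$, where $V$ is graded by $h$ and $E$ by $\mathsf E-\zeta-h$. Each graded piece of $E$ is a self-dual $\hat K$-module by \eqref{eq:slice}. This is because $S$ is symplectic and has pure degree, while $\hat{\mathfrak k}$ and the $\SL_2$-multiplicity spaces of $\hat\fg$ are self-dual. Each $h$-eigenspace of $V^*$ is dual to the eigenspace of $V$ with the same eigenvalue, as $\SL_2$ commutes with $\hat K$. The equality follows.

Hence $m=0$ whenever $\hat\chi_V\ne0$. So $\zeta$ acts trivially, and $\mathsf E$ is neutral. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Applications}\label{sec:appl}

\subsection{Plancherel formula}

Let $X$ be as in Theorem~\ref{thm:main}. As in \S\ref{subsec:neutral}, we have $M^\vee\cong G^\vee\times^KE$ with $E\cong S\oplus(\fg^\vee_f/\mathfrak k)^*$. Let $\mathsf d$ be the grading operator of $E$. It is $1$ on $S$ and at least $2$ on the other summand. Let $K_c\subset K$ be a maximal compact subgroup. Molien's formula gives
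\begin{equation}\label{eq:molien}
\chi_V(t)=\int_{K_c}\frac{\operatorname{tr}(k\,t^h,V)}{\det(1-k\,t^{\mathsf d}\mid E)}\,dk .
\end{equation}

Choose a $p$-adic field $F$, with ring of integers $\fo$ and residue field of order $q$, such that the triple has a split model over $\fo$. Let $\mathcal S$ be the space of locally constant, compactly supported half-densities on $\mathbf X=G(F)\times^{H(F)}\bN(F)$. Let $e\in\mathcal S$ be the \emph{basic function}: the positive $G(\fo)$-invariant unit vector that is constant on $\bN(\fo)$ and supported on $G(\fo)\times^{H(\fo)}\bN(\fo)$. Let $\mathsf T_V$ be the Hecke operator whose Satake transform is the character of $V$.

\begin{Corollary}\label{cor:plancherel}
For every representation $V$ of $G^\vee$,
\[
\langle\mathsf T_Ve,e\rangle=\frac1{P_0(q^{-1/2})}\int_{K_c}\frac{\operatorname{tr}(k\,q^{h/2},V)}{\det(1-k\,q^{-\mathsf d/2}\mid E)}\,dk .
\]
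\end{Corollary}

\begin{proof}
The left hand side is $\int_{H(F)}\mathsf T_V(g)\langle g\mathbf 1,\mathbf 1\rangle\,dg$. Here $\mathbf 1\in L^2(\bN(F))$ is the characteristic function of $\bN(\fo)$, and $H(\fo)$ has volume $1$. Put $t=q^{-1/2}$, and use the Cartan decomposition of $H(F)$. The double coset of $\nu\in Y^+$ has volume $t^{-|\fh|_\nu}P_\nu(t)/P_0(t)$. On it $\langle g\mathbf 1,\mathbf 1\rangle=t^{|\bN|_\nu}$, and $\mathsf T_V(g)=c_{V,\nu}(t)$ by \cite{Lus}. The sum is $\chi_V(t)/P_0(t)$ by \eqref{eq:monopole}. Now apply \eqref{eq:molien}, noting that $kt^h$ and $kt^{-h}$ are conjugate.
\end{proof}

\subsection{The maximal torus and $\SL_2$}

Let $A_X^\vee\subset T^\vee$ be the subtorus with coweight lattice $\Lambda_X$. Let $L$ be the Levi subgroup in the local structure theorem, and $2\rho_L$ the sum of its positive roots. The following proof adapts the orbit method of \cite{Sa1}.

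\begin{Theorem}\label{thm:torus}
Up to conjugation in $G^\vee$, $A_X^\vee$ is a maximal torus of $K$, and $h=2\rho_L$. Thus $\SL_2\to G^\vee$ is conjugate to a principal $\SL_2$ of $L^\vee$.
\end{Theorem}

\begin{proof}
Let $\Omega\subset T^\vee/W$ be the zero set of the annihilator of $e$ in the spherical Hecke algebra. The density in Corollary~\ref{cor:plancherel} is positive, since the graded pieces of $E$ are self-dual. Also $kq^{h/2}$ is conjugate to $kq^{-h/2}$. So $\|\mathsf Te\|^2$ is the integral of the squared modulus of the Satake transform of $\mathsf T$ against this density. Hence $\Omega$ is the Zariski closure of the image of $K_cq^{h/2}$. It is the union of the images of finitely many cosets $k_iT_iq^{h/2}$. Here $k_i\in K_c$ commutes with the torus $T_i\subset K$, and one of the $T_i$ is maximal. In particular $\dim\Omega=\rk K$.

The space $\mathcal S^{G(\fo)}$ embeds in the Jacquet module of $\mathcal S$, compatibly with the Satake isomorphism. Filter this module by the finitely many $B(F)$-orbits on $\mathbf X$. On the piece coming from an orbit, the image in $T(F)$ of the stabilizer acts by a character. So the support of this piece has dimension at most the rank of the weight lattice of the orbit. That rank is at most $\rk\Lambda_X$ \cite[\S2]{Kn}. Therefore $\rk K\le\dim A_X^\vee$.

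The stabilizer of the open orbit is $B\cap L_0$, whose modular character is $|2\rho_L|$. Hence the $B(F)$-eigen half-densities on the open orbit with unramified eigencharacter have normalized parameters in $A_X^\vee q^{\pm\rho_L}$. The sign is immaterial modulo the Weyl group of $L$. Take a positive one, and multiply it by $\prod|f_j|^{s_j}$. Here the $f_j$ are regular $B$-semi-invariants that vanish off the open orbit and whose weights span $\Lambda_X\otimes\mathbb Q$. For all large real $s_j$ the product extends continuously to $\mathbf X$, and it pairs nontrivially with $e$. Thus $\Omega$ contains the image of $A_X^\vee q^{\rho_L}$.

Comparing dimensions, after conjugation we have $A_X^\vee q^{\rho_L}=k_iT_iq^{h/2}$ for some $i$, and $T_i=A_X^\vee$ is a maximal torus of $K$. Taking absolute values gives $h-2\rho_L\in\Lambda_X\otimes\mathbb R$. But $h$ is orthogonal to $\Lambda_X$ for an invariant form, because the $\mathfrak{sl}_2$-triple commutes with $T_i$. So is $2\rho_L$, because $[L,L]\subset L_0$. Hence $h=2\rho_L$.
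\end{proof}

\subsection{Triangle and two-way parts}

\begin{Corollary}\label{cor:linear}
Suppose that the triple is spherical and $\Delta>0$ on $Y\setminus\{0\}$. Then $M^\vee$ is the symplectic representation $\bigoplus V_\nu$, summed over $\nu\in Y^+$ with $\Delta(\nu)=1$.
\end{Corollary}

\begin{proof}
The grading is positive, so the vertex is a $G^\vee$-fixed point. Then $K=G^\vee$, $h=0$ and $M^\vee=S$, with weight $1$. Now use Proposition~\ref{prop:filt}(3).
\end{proof}

The triangle parts of \cite{NT} with dimensions $(n,n)$ and $(n,n+1)$ are the cotangent bundles attached to the triples $(\GL_n\times\GL_n,\GL_n,\CC^n)$ and $(\GL_n\times\GL_{n+1},\GL_n,0)$. In both cases $\Delta(\nu)=\sum|\nu_i|$. So $M^\vee$ is the two-way part with the same dimensions, up to the Chevalley involution of one factor. This agrees with \cite{BFGT}.

For an example outside type $A$, take the model
\[
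G=(\mathrm{GSp}_6\times\mathrm{GSp}_4)/\CC^\times,\qquad H=\mathrm G(\mathrm{Sp}_4\times\mathrm{Sp}_2)/\CC^\times,\qquad\bN=0
\]
of \cite{WZ}. A coweight of $H$ is $(x_1,x_2,x_3)$, with entries all in $\mathbb Z$ or all in $\mathbb Z+\frac12$, and
\[
\Delta=2\max(|x_1|,|x_3|)+2\max(|x_2|,|x_3|)-2|x_3| .
\]
The only dominant solution of $\Delta=1$ is $(\frac12,\frac12,\frac12)$. Hence $M^\vee$ is the $32$-dimensional tensor product of the spin representations of $\mathrm{Spin}_7$ and $\mathrm{Spin}_5$.

\subsection{Moore--Tachikawa varieties}

Moore and Tachikawa \cite{MT} conjectured the existence of a two dimensional topological field theory with values in affine symplectic varieties. Its value $W^b$ on a sphere with $b\ge1$ punctures was constructed as an affine scheme by Ginzburg and Kazhdan and in \cite[\S5]{BFN2}, where the gluing rules are checked. For the group $H^\vee$, it is the S-dual attached to the triple $(H^b,H,0)$, with $H$ embedded diagonally. In type $A$ these schemes are Coulomb branches of star shaped quivers, so \cite{We,Bel} apply. Theorem~\ref{thm:sympl} covers all types.

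\begin{Corollary}
For every connected reductive group and every $b\ge1$, the scheme $W^b$ is a normal affine variety of finite type with symplectic singularities. In particular it has finitely many symplectic leaves.
\end{Corollary}

The last assertion follows from \cite{Ka}. Arakawa \cite{Ar} identified $W^b$ with the associated variety of the genus zero chiral algebra of class $\mathcal S$. These vertex algebras are therefore quasi-lisse in every type.

\end{document}
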